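\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Wirsing's conjecture over number fields]
{Wirsing's conjecture over all but\\ finitely many real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be any transcendental real number, let $n\ge1$ and let
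$\varepsilon>0$. We show that, for all but finitely many number fields
$K\subset\R$, the number $\xi$ is approximable with exponent
$n+1-\varepsilon$ by algebraic numbers of degree at most $n$ over $K$. The
value $n+1$ is the one conjectured by Wirsing over $\Q$, and it is optimal.
Among the fields of a given degree, the number of exceptions is bounded
independently of $\xi$, and the same exponent is reached by algebraic
integers of degree $n+1$ over $K$. We also treat simultaneous approximation by
several conjugates.
\end{abstract}

\maketitle

\section{Introduction}

In 1961, E.~Wirsing \cite{Wi1} asked whether, for each transcendental real
number $\xi$, each $n\ge1$ and each $\varepsilon>0$, the inequality
$|\xi-\alpha|\le H(\alpha)^{-n-1+\varepsilon}$ has infinitely many solutions
in algebraic numbers $\alpha$ of degree at most $n$. The answer is known only
for $n=1$, and for $n=2$ by H.~Davenport and W.~M.~Schmidt \cite{DS1}. In
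place of $n+1$, Wirsing obtained $(n+3)/2$. Sixty years later, D.~Badziahin
and J.~Schleischitz \cite{BS} reached $1+n/\sqrt3$, and the best published
exponent for large $n$ is $1+n/(2-\log2)\approx1+0.765\,n$, due to A.~Po\"els
\cite{Po}. For algebraic integers of degree $n+1$, the known exponents have
remained asymptotic to $n/2$ since the work \cite{DS2} of Davenport and
Schmidt. For approximation by $t\le n/4$ conjugates at once, D.~Roy and
M.~Waldschmidt \cite{RW} found the exponent $(n+1)/(4t^2)$, and G.~Alain
\cite{Al} determined the optimal exponent $2/n$ when $t=n$. We refer to
\cite{Bu} for the history and to \cite{Di,DK} for recent variants.

These questions can be asked over any ground field $K$ which is a
\emph{real number field}, that is, a finite extension of $\Q$ contained in
$\R$. Relative problems of this kind are studied in \cite{RW,Be,PR}, with $K$
fixed. Here we fix $\xi$ and let $K$ vary. We find that the conjectured
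exponents are then the rule, for every $\xi$ and in every degree.

The \emph{height} of a non-zero point $x\in K^r$ is
\[
 H_K(x)=N(\mathfrak a_x)^{-1}\prod_{\sigma}\|\sigma x\|,
\]
where $\sigma$ runs through the embeddings of $K$ into $\C$, the norm is the
Hermitian one, and $\mathfrak a_x$ is the fractional ideal generated by the
coordinates of $x$. A polynomial is identified with its vector of
coefficients, and $H_K(\alpha)$ is the height of the minimal polynomial of
$\alpha$ over $K$. For $K=\Q$ this is the usual height, up to a factor
bounded in terms of the degree. Our main result is the following.

\begin{theoremA}
Let $\xi\in\R$ be transcendental, let $n\ge1$ and let $\varepsilon>0$. For
all but finitely many real number fields $K$, there are infinitely many
algebraic numbers $\alpha$ of degree at most $n$ over $K$ such that
\begin{equation}\label{eq:main}
 |\xi-\alpha|\le H_K(\alpha)^{-n-1+\varepsilon}.
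\end{equation}
\end{theoremA}

The degree of $K$ is not restricted in this statement. When it is fixed, we
can say more.

\begin{theoremB}
Let $n,D\ge1$ and let $\varepsilon>0$. There is an effectively computable
integer $M=M(n,D,\varepsilon)$ such that, for each transcendental $\xi\in\R$,
all but at most $M$ real number fields $K$ of degree $D$ have the following
properties.
\begin{itemize}
\item[(i)] Infinitely many real algebraic numbers of degree exactly $n$ over
$K$ satisfy \eqref{eq:main}.
\item[(ii)] Infinitely many real algebraic integers of degree $n+1$ over $K$
satisfy \eqref{eq:main}.
\item[(iii)] There are arbitrarily large $X$ for which no non-zero
$P\in K[T]$ of degree at most $n$ satisfies both $H_K(P)\le X$ and
$H_K(P)|P(\xi)|/\|P\|\le X^{-n-\varepsilon}$.
\end{itemize}
\end{theoremB}

For example, given $\xi$, one of the fields
$\Q(\sqrt2),\Q(\sqrt3),\Q(\sqrt5),\dots$ attached to the first $M+1$ primes
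has these three properties. Part (iii) is Gel'fond's criterion with the
exponent $n$ of the box principle. Over $\Q$, the exponent obtained in
\cite{DS2} is $2n-1$.

Our last result interpolates between the exponent $n+1$ of Wirsing and the
exponent $2/n$ of Alain.

\begin{theoremC}
Let $1\le t\le n$, let $D\ge(n+1)^4$ be prime and let $\varepsilon>0$. There
is an effectively computable integer $M=M(n,D,\varepsilon)$ such that, for
each transcendental $\xi\in\R$, all but at most $M$ real number fields $K$ of
degree $D$ have the following property. Infinitely many algebraic numbers
$\alpha$ of degree $n$ over $K$, and infinitely many algebraic integers
$\alpha$ of degree $n+1$ over $K$, have $t$ distinct real conjugates
$\alpha_1,\dots,\alpha_t$ over $K$ with
\[
 \max_{1\le i\le t}|\xi-\alpha_i|\le
 H_K(\alpha)^{-\frac{2(n+1)}{t(t+1)}+\varepsilon}.
\]
\end{theoremC}

The exceptional fields depend on $\xi$, $n$ and $\varepsilon$, and the proofs
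do not identify them. In particular $\Q$ may be one of them, so Wirsing's
original question remains open.

If approximation fails over $K$, then geometry of numbers provides, at every
large scale, a polynomial over $K$ which is smaller at $\xi$ than the box
principle predicts. We show that many different fields cannot all carry such
polynomials at every scale. To this end we apply Schmidt's Subspace Theorem to
a tensor product of polynomials taken from different fields. Although $\xi$ is
transcendental, almost all linear forms with algebraic coefficients, in the
sense of dimension, are small at this tensor. No zero estimate is needed to
conclude. We can exchange each factor for the other members of a basis without
altering the data which govern the exceptional subspace, so that this subspace
would have to contain a basis of the whole space.

Several ingredients are borrowed. Averaging over the embeddings of a compositum
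goes back to Wirsing \cite{Wi2}. That the exceptional subspace is determined by
a weight function is due to G.~Faltings and G.~W\"ustholz \cite{FW} (see also
\cite{EF}), and Lemma \ref{lem:subspace} is a simple form of their principle.
Lemma \ref{lem:SW} is a known concentration property of Schur--Weyl duality
(compare \cite{KW}). Section \ref{sec:given} uses an argument of Gel'fond's
type as in \cite{DS2}, and the generalized resultants of \cite{Po}. Section
\ref{sec:large} uses Steinmetz's device for moving targets as in \cite{RV}.
The construction of polynomials in Section \ref{sec:constr} follows
\cite{DS2,BT,Al}. The theorems are proved in Section \ref{sec:proofs}.

Number fields are subfields of $\C$, the inclusion is denoted by $\id$, and
$K[T]_{\le n}$ is the space of polynomials of degree at most $n$. A
\emph{Pl\"ucker vector} of a subspace $W\subset K^r$ is the exterior product
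$\omega$ of one of its bases, and $H_K(W)=H_K(\omega)$. This height is at
least $1$, and at most the product of the heights of the members of any basis.
We use two standard facts, in which the constants depend only on $K$ and $r$.
The first follows from the finiteness of the class number and the unit
theorem, and the second is Siegel's lemma \cite{BV}.
\begin{itemize}
\item[(H1)] If $x\in K^r$ is non-zero and if positive numbers
$a_\sigma=a_{\bar\sigma}$ have product $H_K(x)$, then some multiple
$x'\in\cO_K^r$ of $x$ satisfies $\|\sigma x'\|\asymp a_\sigma$ for all
$\sigma$.
\item[(H2)] Each non-zero subspace $W$ of $K^r$ has a basis
$b_1,\dots,b_w$ with $\prod H_K(b_j)\ll H_K(W)$.
\end{itemize}
Implied constants may depend on $\xi$, on the number fields involved and on
other fixed data, but never on the large parameter $Q$.

\section{Optimality of the exponents}

Fix a real number field $K$ of degree $D$. By (H1), there are $O(X^{n+1})$
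numbers $\alpha$ of degree at most $n$ over $K$ with $H_K(\alpha)\le X$. For a
monic $P\in\cO_K[T]$ we have $H_K(P)=\prod\|\sigma P\|$, with all factors at
least $1$. Splitting their ranges dyadically, we find $O(X^{n+1}(\log X)^D)$
algebraic integers of degree $n+1$ over $K$ with $H_K(\alpha)\le X$. The
Borel--Cantelli lemma then shows that, for almost all $\xi$ and for all $K$,
the number $n+1$ in \eqref{eq:main} cannot be increased. Thus Theorem A and
parts (i) and (ii) of Theorem B are optimal. Part (iii) is optimal by the box
principle.

If $\alpha$ has degree $n$ over $K$ and $t\ge2$ of its conjugates over $K$ lie
within $\rho\le1$ of $\xi$, the norm of its discriminant gives
$1\ll H_K(\alpha)^{2n-2}\rho^{t(t-1)}$, as in \cite[\S2]{Al}. For such
numbers, the exponent in Theorem C therefore cannot exceed
$2(n-1)/(t(t-1))$, and it is optimal when $t=n$.

\begin{remark}
Exceptions do occur in Theorem B. For $n=2$ and small $\varepsilon$, Roy
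\cite{Ro} constructed numbers $\xi$ for which (ii) fails over $\Q$. By a
theorem of P.~Bel \cite{Be} and Jarn\'{\i}k's identity over $K$ \cite{PR},
each real number field fails (iii) for some $\xi$.
\end{remark}

\section{Small points over independent fields}\label{sec:indep}

We use the Subspace Theorem in the following form (\cite{Sc}, see also
\cite[\S1]{EF}). Let $\Omega$ be a number field, let $s\ge2$ and let
$\epsilon>0$. For each embedding $\sigma$ of $\Omega$, let
$L_{\sigma,1},\dots,L_{\sigma,s}$ be linearly independent linear forms on
$\Omega^s$, with $L_{\bar\sigma,i}=L_{\sigma,i}$. Then the non-zero points
$x\in\cO_\Omega^s$ with
\[
 \prod_\sigma\prod_{i=1}^s|\sigma(L_{\sigma,i}(x))|\le H_\Omega(x)^{-\epsilon}
\]
lie in finitely many proper subspaces of $\Omega^s$.

Let $z=z_Q$ be a point of $\cO_\Omega^N$ depending on a parameter $Q$ which
runs through a sequence tending to infinity. Let $\cF$ be the $\Omega$-vector
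space of linear forms on $\Omega^N$, and let $R(z)\subset\cF$ consist of the
forms which vanish at every $z_Q$. We say that $z$ is \emph{stable} if each
form vanishing at infinitely many $z_Q$ belongs to $R(z)$. Since $\cF$ has
finite dimension, $z$ becomes stable on a suitable subsequence. Passing to a
further subsequence then changes neither this property nor $R(z)$.

\begin{lemma}\label{lem:subspace}
Let $z$ be stable and let $c_1,c_2>0$. For each embedding $\sigma$ of $\Omega$,
let $\cG_\sigma=\cG_{\bar\sigma}$ be a subspace of $\cF$ independent of $Q$,
and let $\beta_\sigma=\beta_\sigma(Q)>0$. Suppose that
\[
 \prod_\sigma\beta_\sigma\ll Q^{-c_1[\Omega:\Q]},\qquad
 \|\sigma z\|\ll\beta_\sigma Q^{c_2},\qquad
 |\sigma(F(z))|\ll_F\beta_\sigma\quad(F\in\cG_\sigma).
\]
For a subspace $U$ of $\cF$, put
\[
 \varphi(U)=\frac1{[\Omega:\Q]}\sum_\sigma\dim(U\cap\cG_\sigma)
 -\Big(1-\frac{c_1}{c_2}\Big)\dim U.
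\]
Then $\varphi(U\cap R(z))\ge\varphi(U)$ for every $U$.
\end{lemma}

\begin{proof}
Put $U'=U\cap R(z)$ and $s=\dim U/U'$. We may assume that $s\ge1$. Choose
forms $F_1,\dots,F_s\in U$ with integral coefficients which give a basis of
$U/U'$, and put $x=(F_1(z),\dots,F_s(z))\in\cO_\Omega^s$. This identifies
$U/U'$ with the space of linear forms in $x$. We have
$H_\Omega(x)\ll Q^{c_2[\Omega:\Q]}$ when $x\ne0$ and, by stability, no non-zero
linear form vanishes at $x$ for infinitely many $Q$.

The image of $U\cap\cG_\sigma$ in $U/U'$ has dimension
$g_\sigma=\dim(U\cap\cG_\sigma)-\dim(U'\cap\cG_\sigma)$. Extend a basis of this
image to a basis $L_{\sigma,1},\dots,L_{\sigma,s}$ of $U/U'$, making the same
choice for $\sigma$ and $\bar\sigma$. Then
\[
 \prod_\sigma\prod_{i=1}^s|\sigma(L_{\sigma,i}(x))|
 \ll\prod_\sigma\beta_\sigma^s\,Q^{c_2(s-g_\sigma)}
 \ll Q^{-c_2[\Omega:\Q](\varphi(U)-\varphi(U'))}.
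\]
If $\varphi(U)>\varphi(U')$, this contradicts the Subspace Theorem when
$s\ge2$. When $s=1$, it contradicts the fact that a non-zero algebraic integer
has norm at least $1$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:SW}
Let $w,m\ge1$, let $0\le s\le m$ and let $\eta>0$. Among the multilinear forms
in $s$ vectors $y_1,\dots,y_s\in\Q^w$, consider those which are products of
determinants $\det(y_{j_1},\dots,y_{j_w})$ and of at most $\eta m$ single
coordinates. They span a space of dimension at least
$(1-w^3/(\eta^2m))\,w^s$.
\end{lemma}

\begin{proof}
Under the symmetric group $\mathfrak S_s$, the space of all multilinear forms
splits into isotypic components indexed by the partitions
$\lambda_1\ge\dots\ge\lambda_w\ge0$ of $s$ (see \cite[Lectures 4 and 6]{FH}).
The component of $\lambda$ is spanned by forms which are alternating in the
variables of each column of some tableau of shape $\lambda$. There are
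$\lambda_w$ columns of length $w$, so such a form is the product of
$\lambda_w$ determinants and of a multilinear form in the other
$s-w\lambda_w$ vectors.

Give $\lambda$ the probability $w^{-s}$ times the dimension of its component.
The sum of all transpositions acts on this component as the scalar
$\frac12\sum_i\lambda_i(\lambda_i-2i+1)$, and each transposition has trace
$w^{s-1}$ on the whole space. Hence $\sum_i\lambda_i(\lambda_i-2i+1)$ has mean
$s(s-1)/w$. As $\lambda$ is non-increasing, we have
$\sum_i(2i-1)\lambda_i\le ws$. Thus $\sum_i(\lambda_i-s/w)^2$ has mean at most
$ws\le wm$. By Markov's inequality, $s-w\lambda_w>\eta m$ holds with
probability at most $w^3/(\eta^2m)$.
\end{proof}

Let $K$ be a real number field and let $A\in\mathrm{GL}_r(\R)$. For a non-zero
$x\in K^r$, and for a subspace $W\subset K^r$ of dimension $w\ge1$ with
Pl\"ucker vector $\omega$, put
\[
 H_{K,A}(x)=H_K(x)\frac{\|Ax\|}{\|x\|},\qquad
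 \rho_A(W)=\frac{\|(\wedge^wA)\,\omega\|}{\|\omega\|}.
\]
The next result says that, if many independent fields have points of small
twisted height, then a subspace defined over their common subfield accounts for
it. The matrix $A$ is arbitrary.

\begin{proposition}\label{prop:indep}
Let $r,D\ge1$ and let $0<\delta\le1$. There is an effectively computable
integer $m_0=m_0(r,D,\delta)$ with the following property. Let
$K_1,\dots,K_{m_0}$ be real number fields of degree $D$ which are linearly
disjoint over a common subfield $k$, and put $e=[K_i:k]$. Let $Q$ be large
enough in terms of $r$, $\delta$ and these fields. Let $A\in\mathrm{GL}_r(\R)$
be such that $A$ and $A^{-1}$ have operator norm at most $Q$. Let
$x_i\in K_i^r$ be non-zero and put $X=\max_iH_{K_i,A}(x_i)$. Then some non-zero
subspace $W$ of $k^r$ satisfies
\[
 H_k(W)^e\rho_A(W)\le(Q^\delta X)^{\dim W}.
\]
\end{proposition}

Here linear disjointness means that the compositum has degree $e^{m_0}$ over
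$k$.

\begin{proof}
Put $\eta=\delta/(24D)$, $m=\lfloor r^3/\eta^3\rfloor+1$, $m_0=r^2m$ and
$d=[k:\Q]$. Suppose that there is a sequence of counterexamples
$(Q,A,x_1,\dots,x_{m_0})$ with $Q\to\infty$. The failure for $W=k^r$ gives
$X\le Q$. It follows that $H_{K_i}(x_i)\le Q^2$. We also have $X\ge Q^{-1}$.

Extract from the $x_i$ a basis of their span in $\R^r$, then a basis of the
span of the remaining points, and so on, $rm$ times. These spans are non-zero
and non-increasing, so $m$ of them coincide. This gives disjoint sets of
indices $I_1,\dots,I_m$, each indexing a basis of the same space. The ratios of
the Pl\"ucker coordinates of this space lie in the compositum of the $K_i$ with
$i\in I_1$, and in the compositum of those with $i\in I_2$. Hence they lie in
$k$, and the space is spanned by a subspace $W$ of $k^r$. Passing to a
subsequence, we may assume that $I_1,\dots,I_m$ and $w=\dim W$ do not depend on
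$Q$. Put
\[
 h=H_k(W)^{1/d},\qquad a=X^{1/D}h^{-1/w},\qquad b=a\,\rho_A(W)^{-1/w}.
\]
We have $h\le\prod_{i\in I_1}H_{K_i}(x_i)^{1/D}\le Q^{2w}$ and
$\rho_A(W)\le Q^w$. Since the conclusion fails for $W$, we get
\begin{equation}\label{eq:ab}
 \min(a,b)\ge Q^{-4},\qquad
 a^{D-1}b=X\big(H_k(W)^e\rho_A(W)\big)^{-1/w}<Q^{-\delta}.
\end{equation}

By (H1) and (H2), $W$ has a basis $v_1,\dots,v_w\in\cO_k^r$ with
$\|\sigma v_j\|\gg1$ and $\prod_j\|\sigma v_j\|\ll h$ for all $\sigma$. Its
Pl\"ucker vector $\omega$ satisfies $\|\sigma\omega\|\ll h$ and
$\prod_\sigma\|\sigma\omega\|=N(\mathfrak a_\omega)h^d$. So
$N(\mathfrak a_\omega)\ll1$ and $\|\sigma\omega\|\asymp h$. By (H1) again, we
may rescale each $x_i$ so that
\[
 x_i\in N(\mathfrak a_\omega)\cO_{K_i}^r,\qquad \|Ax_i\|\ll X^{1/D},\qquad
 \|\sigma x_i\|\ll X^{1/D}\quad(\sigma\ne\id).
\]
For $i\in I_1\cup\dots\cup I_m$, let $y_i$ be the vector of coordinates of
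$x_i$ in the basis $v_1,\dots,v_w$. By Cramer's rule, $y_i\in\cO_{K_i}^w$ and
$\|\sigma y_i\|\ll\|\sigma x_i\|\ll Q^2$ for all $\sigma$. The exterior product
of any $w$ of these $x_i$ is $\omega$ times the determinant of the
corresponding $y_i$.

Let $\Omega$ be the compositum of all the $K_i$. Fix
$\mathbf i=(i_1,\dots,i_m)\in I_1\times\dots\times I_m$ and put
\[
 z(\mathbf i)=y_{i_1}\otimes\dots\otimes y_{i_m}.
\]
We may assume that all these sequences are stable. The space $\cF$ now consists
of the multilinear forms in $m$ vectors of $\Omega^w$. For an embedding
$\sigma$ of $\Omega$, let $S(\sigma)$ be the set of $j$ such that $\sigma$ is
the identity on $K_{i_j}$. As the fields are real,
$S(\bar\sigma)=S(\sigma)$. A determinant of $w$ vectors $\sigma y_{i_j}$ is
$\ll X^{w/D}/h=a^w$ if none of the indices $j$ lies in $S(\sigma)$. If all of
them do, then applying $\wedge^wA$ shows that it is $\ll b^w$.

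For $S\subset\{1,\dots,m\}$, let $\cG(S)\subset\cF$ be spanned by the tensor
product of the two spaces of Lemma \ref{lem:SW} attached to $S$ and to its
complement. By the choice of $m$,
\begin{equation}\label{eq:dimG}
 \dim\cG(S)>(1-2\eta)\dim\cF.
\end{equation}
Each generator of $\cG(S)$ has at most $2\eta m$ single coordinates among its
factors. Each of these contributes $\ll Q^2\le Q^6\min(a,b)$. Hence, on setting
\[
 \cG_\sigma=\cG(S(\sigma)),\qquad
 \beta_\sigma=a^{m-|S(\sigma)|}\,b^{|S(\sigma)|}\,Q^{12\eta m},
\]
we have $|\sigma(F(z(\mathbf i)))|\ll\beta_\sigma$ for $F\in\cG_\sigma$, and
$\|\sigma z(\mathbf i)\|\ll\beta_\sigma Q^{6m}$. Each $j$ lies in $S(\sigma)$
for a proportion $1/D$ of the embeddings. So, by \eqref{eq:ab}, the geometric
mean of the $\beta_\sigma$ is at most $Q^{-\delta m/D+12\eta m}=Q^{-12\eta m}$.
Lemma \ref{lem:subspace} applies with $c_1=12\eta m$ and $c_2=6m$, and
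\eqref{eq:dimG} gives $\varphi(\cF)>0$.

The function $\varphi$ does not depend on $\mathbf i$. Indeed, it depends only
on the distribution of $S(\sigma)$, and a non-empty set $S$ is contained in
$S(\sigma)$ for a proportion $1/(de^{|S|})$ of the embeddings. We may therefore
apply the lemma to all choices of $\mathbf i$ in turn, and we obtain
\[
 \varphi\Big(\bigcap_{\mathbf i}R(z(\mathbf i))\Big)\ge\varphi(\cF)>0.
\]
For each $Q$, the tensors $z(\mathbf i)$ form a basis of
$(\Omega^w)^{\otimes m}$, so the intersection is zero. As $\varphi(0)=0$, this
is a contradiction.
\end{proof}

\section{Fields of a given degree}\label{sec:given}

From now on we fix a transcendental $\xi\in\R$ and integers $1\le t\le n$, and
we put
\[
 r=n+1,\qquad u_j=\max(t-j,0),\qquad
 u=\frac{u_0+\dots+u_n}{r}=\frac{t(t+1)}{2r}.
\]
Write $P^{[j]}=P^{(j)}/j!$. For $Q\ge1$, define a linear map $A_Q$ from
$\R[T]_{\le n}=\R^r$ to $\R^r$ by
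\[
 A_QP=\big(Q^{u_j}P^{[j]}(\xi)\big)_{0\le j\le n}.
\]
It has determinant $Q^{ru}$ and satisfies $\|P\|\ll\|A_QP\|\ll Q^n\|P\|$. We
say that a real number field $K$ is \emph{$\delta$-regular} if there are
arbitrarily large $Q$ such that
\begin{equation}\label{eq:reg}
 H_{K,A_Q}(P)\ge Q^{u-\delta}\qquad\text{for all non-zero }P\in K[T]_{\le n}.
\end{equation}
The aim of this section is the following statement.

\begin{proposition}\label{prop:given}
Let $D\ge1$ and $0<\delta\le1$. Suppose that $t=1$, or that $D\ge r^4$ is
prime. The number of real number fields of degree $D$ which are not
$\delta$-regular is effectively bounded in terms of $n$, $D$ and $\delta$.
\end{proposition}

We need values of $Q$ for which the subspace of Proposition \ref{prop:indep}
cannot exist. Fix a real number field $k$ of degree $d$. Let $\mathrm M$ denote
the Mahler measure and, for a non-zero $P\in k[T]$, put
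\[
 h(P)=\log\Big(N(\mathfrak a_P)^{-1}\prod_\sigma\mathrm M(\sigma P)\Big),
 \qquad v(P)=\log\frac{\mathrm M(P)}{|P(\xi)|}.
\]
Both functions vanish on constants and turn products into sums. We have
$h(P)\ge0$ and, in bounded degree, $h(P)=\log H_k(P)+O(1)$. Every basis
$F_0,\dots,F_N$ of $k[T]_{\le N}$ satisfies
\begin{equation}\label{eq:det}
 \min_iv(F_i)\le\sum_ih(F_i)+O(1).
\end{equation}
To see this, note that its determinant is a non-zero element of
$\prod\mathfrak a_{F_i}$ whose image under $\sigma$ is
$\ll\prod\mathrm M(\sigma F_i)$. For $\sigma=\id$, expanding the $F_i$ in
powers of $T-\xi$ improves this bound by the factor
$\max|F_i(\xi)|/\mathrm M(F_i)$. Taking the norm gives \eqref{eq:det}.

\begin{lemma}\label{lem:gelfond}
Let $N\ge1$. There are arbitrarily large $\gamma$ such that every non-zero
$G\in k[T]_{\le N}$ with $h(G)\le\gamma$ satisfies
$v(G)\le\gamma\deg G+(N+1)h(G)$.
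\end{lemma}

\begin{proof}
Otherwise, by additivity, for each large $\gamma$ there is a monic irreducible
$C_\gamma\in k[T]_{\le N}$ with $h(C_\gamma)\le\gamma$ and
$v(C_\gamma)>\gamma\deg C_\gamma+(N+1)h(C_\gamma)$. Since
$v(C_\gamma)\to\infty$, Northcott's theorem gives $h(C_\gamma)\to\infty$. Put
$C'=C_\gamma$ and $C=C_{h(C')-1}$. Then $h(C)<h(C')\le\gamma$, so $C$ and $C'$
are coprime. With $B=h(C')\deg C+h(C)\deg C'$, we find
\[
 v(C)>B+h(C)-N,\qquad v(C')>B+h(C').
\]
The polynomials $T^iC$ with $i<\deg C'$ and $T^jC'$ with $j<\deg C$ form a
basis as in \eqref{eq:det}, whence $\min(v(C),v(C'))\le B+O(1)$. Thus $h(C)$
remains bounded as $\gamma\to\infty$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:scale}
Suppose that $t=1$ and $e\ge2$, or that $e\ge r^4$. There is a sequence of
values of $Q$ tending to infinity along which
\[
 H_k(W)^e\rho_{A_Q}(W)\gg Q^{u\dim W},
\]
uniformly for all non-zero subspaces $W$ of $k[T]_{\le n}$.
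\end{lemma}

\begin{proof}
Write $w=\dim W$ and $\rho=\rho_{A_Q}(W)$. The number $\rho$ is the product of
the singular values of $A_Q$ on the real span of $W$, and each of these is
$\gg1$. So $\rho\gg\|A_QP\|/\|P\|\gg1$ for each non-zero $P\in W$.

\emph{First case: $t=1$ and $e\ge2$.} We may assume that $e=2$. Take $\gamma$
from Lemma \ref{lem:gelfond} with $N=n$, and put $Q=\exp(2r\gamma)$. We must
show that $2\log H_k(W)+\log\rho\ge2w\gamma-O(1)$. Let $P_1,\dots,P_w$ be a
basis of $W$ as in (H2), numbered so that $h(P_i)\le\gamma$ exactly when
$i\le j$. If $j=0$ we are done. Otherwise put $v_0=\min_{i\le j}v(P_i)$. Since
$\log\rho\ge2r\gamma-v_0-O(1)$, it suffices to prove that
\begin{equation}\label{eq:v0}
 v_0\le\sum_{i\le j}h(P_i)+2(r-j)\gamma+O(1).
\end{equation}

Let $G$ be the greatest common divisor of $P_1,\dots,P_j$, let $g$ be its
degree, and write $P_i=GR_i$. Let $n'\le n-g$ be the largest degree of the
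$R_i$. Let $U_l$ be the span of the polynomials $T^aR_i$ with $0\le a\le l$,
and let $c_l$ be its codimension in $k[T]_{\le n'+l}$. The $R_i$ generate the
unit ideal, so $U_l$ contains all polynomials of degree less than $n'$ when $l$
is large. Division by an $R_i$ of degree $n'$ then gives $c_l=0$. Moreover
$U_{l+1}=U_l+TU_l$ and $TU_{l-1}\subset U_l\cap TU_l$, so the sequence $(c_l)$
is convex. It therefore decreases strictly until it vanishes, and $c_l=0$ for
$l=c_0=n'+1-j\le r-g-j$.

Thus $R_1,\dots,R_j$, together with $2c_0$ of the polynomials $T^aR_i$, form a
basis of $k[T]_{\le n'+c_0}$. By \eqref{eq:det},
\[
 v_0-v(G)\le\sum_{i\le j}\big(h(P_i)-h(G)\big)
 +2(r-g-j)\big(\gamma-h(G)\big)+O(1).
\]
Since $h(G)\le\gamma$, we also have $v(G)\le g\gamma+rh(G)$. Adding these
inequalities gives
\[
 v_0\le\sum_{i\le j}h(P_i)+2(r-j)\gamma-g\big(\gamma-h(G)\big)-(r-g-j)h(G)+O(1),
\]
which implies \eqref{eq:v0}.

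\emph{Second case: $e\ge r^4$.} Take $\gamma$ from Lemma \ref{lem:gelfond} with
$N=\lfloor r^2/4\rfloor$, and put $Q=\exp(r^3\gamma/t)$. If $w=r$, then
$\rho=Q^{ru}$. If $\log H_k(W)\ge\gamma/2$, then
$H_k(W)^e\ge Q^{tr/2}\ge Q^{ru}$. In the remaining case, choose a basis
$P_1,\dots,P_w$ of $W$ whose Pl\"ucker vector $\omega$ is integral, with
$\|\sigma\omega\|\asymp H_k(W)^{1/d}$ for all $\sigma$. The Wronskian
$G=\det(P_i^{[j-1]})_{1\le i,j\le w}$ is non-zero and has degree at most
$w(r-w)\le N$. Its coefficients are fixed integral linear forms in $\omega$. So
$h(G)\le\gamma$ for large $\gamma$, and then $v(G)\le(r^2/2+1)\gamma$. As
$\prod_\sigma\mathrm M(\sigma G)\ge1$, we have
$\mathrm M(G)\gg\|\omega\|/H_k(W)$. Therefore
\[
 |G(\xi)|/\|\omega\|\gg\exp\big(-(r^2+3)\gamma/2\big)\ge Q^{-t/r}.
\]
One coordinate of $(\wedge^wA_Q)\omega$ is $Q^{u_0+\dots+u_{w-1}}G(\xi)$, and
\[
 u_0+\dots+u_{w-1}-wu=\frac1r\sum_{0\le i<w\le j\le n}(u_i-u_j)
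 \ge\frac{u_0-u_n}{r}=\frac tr.
\]
Hence $\rho\gg Q^{wu}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:given}]
We may assume that $D\ge2$. Put $m_0=m_0(r,D,\delta/(2r))$, and let $\cK$ be a
finite set of real number fields of degree $D$ which are not $\delta$-regular.
Starting from $\Omega_0=\Q$, proceed as follows for $j=0,1,\dots$. Remove from
$\cK$ the subfields of $\Omega_j$. Among the remaining fields, keep a largest
class having the same intersection $k_j$ with $\Omega_j$. Choose $K_{j+1}$ in
this class, and let $\Omega_{j+1}$ be the Galois closure of $\Omega_jK_{j+1}$
over $\Q$.

The number of subfields of $\Omega_j$ is effectively bounded in terms of $j$
and $D$. So, if $|\cK|$ exceeds an effective bound depending on $m_0$ and $D$,
we can make $Dm_0$ steps. The fields $k_0\subset k_1\subset\cdots$ have degree
less than $D$, so $m_0$ consecutive ones are equal to the same field $k$. Since
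$\Omega_j$ is Galois, $K_{j+1}$ and $\Omega_j$ are linearly disjoint over
$k_j$. We obtain $m_0$ fields of $\cK$ which are linearly disjoint over $k$, of
relative degree $e\ge2$. If $D$ is prime, then $e=D$.

For every large $Q$, each of these fields has a polynomial violating
\eqref{eq:reg}. Apply Proposition \ref{prop:indep} to $A_Q$, with $Q^r$ in
place of $Q$ and $\delta/(2r)$ in place of $\delta$. For every large $Q$, it
provides a non-zero $W\subset k[T]_{\le n}$ with
$H_k(W)^e\rho_{A_Q}(W)\le Q^{(u-\delta/2)\dim W}$. This contradicts Lemma
\ref{lem:scale}.
\end{proof}

\section{Fields of large degree}\label{sec:large}

When the degrees of the fields differ, their polynomials can no longer be
exchanged with one another. We exchange instead the conjugates of each
polynomial, one field at a time. Call a real number field $K$ \emph{tame} if
there is a $\kappa\ge0$ such that
\begin{equation}\label{eq:tame}
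 |P(\xi)|\gg\|P\|\,H_K(P)^{-\kappa}\qquad
 \text{for all non-zero }P\in K[T]_{\le n}.
\end{equation}
Subfields of a tame field are tame.

\begin{proposition}\label{prop:large}
Let $t=1$ and $0<\delta\le1$. All but finitely many tame fields are
$\delta$-regular.
\end{proposition}

\begin{proof}
Suppose that $\cK$ is an infinite set of tame fields which are not
$\delta$-regular. By Proposition \ref{prop:given}, it contains only finitely
many fields of each degree. Put $\eta=\delta/(4r^2)$ and fix positive integers
$m$ and $l$ with
\begin{equation}\label{eq:m}
 (nm+1)\exp(-2\eta^2m)<\eta,\qquad 2^l>(lm+1)^{2^rm}.
\end{equation}
By Ramsey's theorem, we may fix $J$ such that each colouring of the pairs from
$\{0,\dots,J\}$ with $r$ colours has a monochromatic set of size $m+1$.

\smallskip
\emph{Step 1. Choice of the fields.} Starting from $\Omega_0=\Q$, proceed as
follows for $j=0,\dots,J-1$. Replace $\cK$ by an infinite subset whose members
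have the same intersection $k_j$ with $\Omega_j$. The field $k_j$ satisfies
\eqref{eq:tame} with some exponent $\kappa_j$. Remove from $\cK$ the fields of
degree less than
\[
 E_j=(l+3)(\kappa_j+1)[k_j:\Q]^2/\eta.
\]
Choose $K_{j+1}\in\cK$, and let $\Omega_{j+1}$ be the Galois closure of
$\Omega_jK_{j+1}$ over $\Q$.

Put $D_i=[K_i:\Q]$ and $X=Q^{1/r-\delta}$. For each large integer $Q$, the
failure of \eqref{eq:reg} and (H1) provide a non-zero
$P_i\in\cO_{K_i}[T]_{\le n}$ with
\begin{equation}\label{eq:Pi}
 \|\sigma P_i\|\ll X^{1/D_i}\quad\text{for all }\sigma,\qquad
 |P_i(\xi)|\ll Q^{-1}X^{1/D_i}.
\end{equation}
Colour a pair $j<i$ by the dimension of the span of the conjugates of $P_i$
over $\Omega_j$. Along a subsequence of values of $Q$, the same set
$j_0<\dots<j_m$ is monochromatic, with the same colour $w$. Put $k=k_{j_0}$,
$d=[k:\Q]$, $\kappa=\kappa_{j_0}$, $E=E_{j_0}$ and $\theta=(\kappa+1)d/E$, so
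that
\begin{equation}\label{eq:theta}
 (l+3)\theta=\eta/d.
\end{equation}

We keep only these indices and rename them $0,\dots,m$. We now have Galois
extensions $\Omega_0\subset\dots\subset\Omega_m=\Omega$ of $\Q$ and, for
$1\le i\le m$, fields $K_i\subset\Omega_i$ with $K_i\cap\Omega_0=k$ and
$D_i\ge E$. The conjugates of $P_i$ over $\Omega_{i-1}$ span the same space
$W_i$, of dimension $w$, as its conjugates over $\Omega_0$. Since $K_i$ and
$\Omega_0$ are linearly disjoint over $k$, the latter are the $\tau P_i$ where
$\tau$ runs through all $k$-embeddings of $K_i$. In particular $W_i$ is defined
over $k$. Below, whenever there are finitely many possibilities for a choice,
we pass to a subsequence along which it does not depend on $Q$.

\smallskip
\emph{Step 2. Coordinates on $W_i$.} We have
$H_k(W_i)^{1/d}\ll X^{w/D_i}\le Q^{1/E}$. So $W_i$ has a Pl\"ucker vector
$\omega_i$ with coordinates in $\cO_k$ and with
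$\|\sigma\omega_i\|\ll Q^{1/E}\le Q^\theta$ for all $\sigma$. Choose a non-zero
coordinate $\Delta_i$ of $\omega_i$. For $P\in W_i$, let
$y(P)=(y_1,\dots,y_w)$ be the vector formed by the $w$ coefficients of $P$
which correspond to this minor. By Cramer's rule,
\begin{equation}\label{eq:cramer}
 \Delta_iP=y_1B_{i,1}+\dots+y_wB_{i,w},
\end{equation}
where the $B_{i,a}\in\cO_k[T]_{\le n}$ are non-zero and each of their
coefficients is $0$ or, up to sign, a fixed coordinate of $\omega_i$. We have
$H_k(B_{i,1})\ll Q^{d/E}$ and, by integrality, $\|B_{i,1}\|\gg Q^{-d/E}$. As
$k$ is tame, this gives
\begin{equation}\label{eq:B}
 |B_{i,1}(\xi)|\gg Q^{-\theta}.
\end{equation}

We may assume that the vector of all monomials of degree at most $lm$ in the
coordinates of $\omega_1,\dots,\omega_m$ is stable. Each such monomial is a
sequence indexed by $Q$. For $\nu\le lm$, let $\cA_\nu$ be the $k$-vector space
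of sequences spanned by those of degree at most $\nu$. Since
$1\le\dim\cA_\nu\le(\nu+1)^{2^rm}$, it follows from \eqref{eq:m} that
\begin{equation}\label{eq:double}
 \dim\cA_{\nu+m}\le2\dim\cA_\nu
\end{equation}
for some $\nu\le(l-1)m$. Fix this $\nu$, and let $\mu$ be a vector of monomials
forming a basis of $\cA_\nu$. As $\mu$ has coordinates in $k$, we have
$R(\mu)=0$ over $\Omega$ as well.

\smallskip
\emph{Step 3. The tensors.} The $D_i/d$ $k$-embeddings of $K_i$ fall into
orbits under the normal subgroup $\Gal(\Omega/\Omega_{i-1})$. We call these
orbits \emph{blocks}. They are permuted transitively by $\Gal(\Omega/k)$. So
they have a common size $e_i$, and the $\tau P_i$ with $\tau$ in any one block
span $W_i$. Call a subset of a block \emph{basic} if it indexes a basis of
$W_i$. The images of a basic set under $\Gal(\Omega/\Omega_{i-1})$ are basic.
By averaging, one of them avoids any given set of fewer than $e_i/w$ elements.
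Hence we can choose $\lceil e_i/w^2\rceil$ disjoint basic sets in each block.
We call them the \emph{slots of level $i$}. Their number is $p_iD_i/d$, where
\[
 p_i=\lceil e_i/w^2\rceil/e_i\ge r^{-2}.
\]

A \emph{selection} $\tau$ is the choice of one embedding $\tau_s$ in each slot
$s$ of each level. Put $y_s=y(\tau_sP_i)$ when $s$ has level $i$, and
\[
 z_j(\tau)=\mu\otimes\bigotimes_{s\text{ of level}\,\le j}y_s
 \qquad(0\le j\le m).
\]
We may assume that all these sequences are stable. The space of linear forms in
$z_m(\tau)$ is $\cF=\cF_0\otimes\dots\otimes\cF_m$, where $\cF_0$ corresponds
to $\mu$ and $\cF_i$ to the slots of level $i$. We write $\cF_{\le j}$ and
$\cF_{>j}$ for the partial products.

For $\sigma\in\Gal(\Omega/\Q)$, let $S(\sigma)$ be the set of slots $s$ with
$\sigma\tau_s=\id$. It contains at most one slot of each level, it is empty
unless $\sigma$ fixes $k$, and $S(\bar\sigma)=S(\sigma)$. A slot of level $i$
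lies in $S(\sigma)$ for a proportion $1/D_i$ of the $\sigma$. So the mean of
$|S(\sigma)|$ is
\[
 p=(p_1+\dots+p_m)/d\ge m/(r^2d).
\]
By \eqref{eq:Pi}, we have $\|\sigma z_m(\tau)\|\ll X^pQ^{lm\theta}$.

\smallskip
\emph{Step 4. Small forms.} Let $S$ be a set containing at most one slot of
each level. A form $F\in\cF$ with coefficients in $k$ can be viewed as a
multilinear form in the vectors $y_s$ with coefficients in $\cA_\nu$. For each
$s\in S$, of level $i$ say, replace the variable $y_{s,1}$ by the new variable
\[
 \ell_s=y_{s,1}B_{i,1}(T)+\dots+y_{s,w}B_{i,w}(T),
\]
and multiply $F$ by $B_{i,1}(T)$. The result $\widetilde F$ is multilinear in
the new variables. Its coefficients are polynomials in $T$ of degree at most
$nm$ with coefficients in $\cA_{\nu+m}$. Let $\cG(S)\subset\cF$ be spanned by
those $F$ for which $\widetilde F$ contains no monomial involving fewer than
$|S|/w-\eta m$ of the variables $\ell_s$. Thus $\cG(\emptyset)=\cF$.

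In a monomial chosen at random, the number of variables $\ell_s$ is binomial
with parameters $|S|\le m$ and $1/w$. By Hoeffding's inequality, the excluded
monomials form a proportion at most $\exp(-2\eta^2m)$ of all monomials.
Counting linear conditions with \eqref{eq:double} and \eqref{eq:m}, we get
\begin{equation}\label{eq:dimG2}
 \dim\cG(S)>(1-2\eta)\dim\cF.
\end{equation}

Suppose that $\sigma$ fixes $k$, and let $F$ be one of the generators of
$\cG(S(\sigma))$. Evaluate $\widetilde F$ at $T=\xi$ and at the vectors
$\sigma y_s$. For $s\in S(\sigma)$ of level $i$, we have $\sigma y_s=y(P_i)$.
So, by \eqref{eq:cramer}, $\ell_s$ takes the value
$\Delta_iP_i(\xi)\ll Q^{\theta-1}X^{1/D_i}$. The coefficients of $\widetilde F$
are $\ll Q^{lm\theta}$. Using \eqref{eq:B}, we obtain
\[
 |\sigma(F(z_m(\tau)))|\ll X^p\,Q^{(l+2)m\theta}\,Q^{\eta m-|S(\sigma)|/w}.
\]
Put $\cG_\sigma=\cG(S(\sigma))$ and
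\[
 \beta_\sigma=\begin{cases}
 X^pQ^{\eta m/d}\,Q^{\eta m-|S(\sigma)|/r}&\text{if $\sigma$ fixes $k$},\\
 X^pQ^{\eta m/d}&\text{otherwise}.\end{cases}
\]
By \eqref{eq:theta} and $w\le r$, we have
$|\sigma(F(z_m(\tau)))|\ll\beta_\sigma$ for all $\sigma$ and all
$F\in\cG_\sigma$, and $\|\sigma z_m(\tau)\|\ll\beta_\sigma Q^m$. The geometric
mean of the $\beta_\sigma$ is $Q^{-\delta p+2\eta m/d}\le Q^{-2\eta m/d}$. So
Lemma \ref{lem:subspace} applies with $c_1=2\eta m/d$ and $c_2=m$. Let
$\varphi_\tau$ be the corresponding function. Only a proportion $1/d$ of the
$\sigma$ fix $k$, and $\cG_\sigma=\cF$ for the others. Hence \eqref{eq:dimG2}
gives
\begin{equation}\label{eq:pos}
 \varphi_\tau(\cF)>0.
\end{equation}

\smallskip
\emph{Step 5. Exchange of conjugates.} We claim that, for $1\le j\le m$ and
$U\subset\cF_{\le j}$, the number $\varphi_\tau(U\otimes\cF_{>j})$ depends only
on the part of $\tau$ of level less than $j$.

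A permutation $\pi$ of the slots of one level $i>j$ preserves
$U\otimes\cF_{>j}$ and maps $\cG(S)$ to $\cG(\pi S)$. So the dimension of
$(U\otimes\cF_{>j})\cap\cG(S)$ depends only on the slots of $S$ of level at
most $j$, and on the set of higher levels which $S$ meets. Now take $\sigma$ at
random in $\Gal(\Omega/k)$, and condition on its restriction to
$\Omega_{i-1}$. This determines the part of $S(\sigma)$ of level less than $i$.
The restriction of $\sigma^{-1}$ to $K_i$ is then uniformly distributed in one
block. Hence each slot of that block is the element of level $i$ of $S(\sigma)$
with probability $1/e_i$, whatever embeddings were selected. In particular
$S(\sigma)$ meets level $i$ with probability $p_i$, independently of its part
of lower level. Using the first statement for $i=j$ and the second for $i>j$
proves the claim.

We now show by descending induction on $j$ that, for all $\tau$ and all
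$U\subset\cF_{\le j}$,
\begin{equation}\label{eq:peel}
 \varphi_\tau\big((U\cap R(z_j(\tau)))\otimes\cF_{>j}\big)
 \ge\varphi_\tau(U\otimes\cF_{>j}).
\end{equation}
For $j=m$ this is Lemma \ref{lem:subspace}. Suppose that it holds for some
$j\ge1$. Fix $\tau$, and let $\tau'$ run through the selections which agree
with $\tau$ outside level $j$. For each $Q$, the corresponding tensor products
of the vectors $y_s$ of level $j$ form a basis of the space dual to $\cF_j$.
Therefore
\[
 \bigcap_{\tau'}R(z_j(\tau'))=R(z_{j-1}(\tau))\otimes\cF_j.
\]
By the claim, $\varphi_{\tau'}$ and $\varphi_\tau$ agree on the spaces
$U\otimes\cF_{>j}$. So we may apply \eqref{eq:peel} for all $\tau'$ in turn,
starting from $U'\otimes\cF_j$ with $U'\subset\cF_{\le j-1}$. This gives
\eqref{eq:peel} for $j-1$.

Finally, take $j=0$ and $U=\cF_0$. Since $R(\mu)=0$, we get
$0\ge\varphi_\tau(\cF)$, contrary to \eqref{eq:pos}.
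\end{proof}

\section{Construction of polynomials}\label{sec:constr}

We return to an arbitrary $t$ with $1\le t\le n$.

\begin{proposition}\label{prop:constr}
Let $K$ be $\delta$-regular. For arbitrarily large $Q$, there are in $\cO_K[T]$
a polynomial of degree $n$ and a monic polynomial of degree $n+1$, each of
which is irreducible over $K$, has height $H_K\ll Q^{u+r\delta}$, and has at
least $t$ real roots between $\xi$ and $\xi+(t+1)/Q$.
\end{proposition}

\begin{proof}
Let $D=[K:\Q]$, and let $Q\to\infty$ through values satisfying \eqref{eq:reg}.
The group $\Lambda=\cO_K[T]_{\le n}$ is a lattice of rank $rD$ in
$\Lambda\otimes\R$. Equip this space with the norm
\[
 |P|_Q=\max\Big(\|A_QP\|,\ \max_{\sigma\ne\id}\|\sigma P\|\Big),
\]
whose unit ball has volume $\asymp Q^{-ru}$. Let
$\lambda_1\le\dots\le\lambda_{rD}$ be the successive minima. Since
$|P|_Q^D\ge H_{K,A_Q}(P)$ for non-zero $P\in\Lambda$, we have
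$\lambda_1^D\ge Q^{u-\delta}$. Among $nD+1$ points which are linearly
independent over $\Q$, there are $r$ which are linearly independent over $K$.
Multiplying these by an integral basis of $K$ shows that
$\lambda_{rD}\ll\lambda_{nD+1}$. Minkowski's second theorem then gives
\[
 \lambda_{rD}^D\ll Q^{ru}\lambda_1^{-nD}\le Q^{u+n\delta}.
\]
Put $Y=Q^{(u+r\delta)/D}$, so that $\lambda_{rD}=o(Y)$. Fix a prime $p$ which
is unramified in $K$. Every point of $\Lambda\otimes\R$ lies within $o(Y)$ of
every coset of $p^2\Lambda$. Put
\[
 R(T)=Y\prod_{i=1}^t\Big(T-\xi-\frac iQ\Big).
\]

In degree $n$, choose $P\in T^n+p+p^2\Lambda$ within $o(Y)$ of the point whose
component at $\id$ is $R$ and whose other components vanish. In degree $n+1$,
take $P=T^{n+1}+P_0$, where $P_0\in p+p^2\Lambda$ is chosen in the same way with
$R+(T-\xi)^{n+1}-T^{n+1}$ in place of $R$. In both cases $P$ satisfies
Eisenstein's criterion at a prime above $p$, and $H_K(P)\ll Y^D$. Moreover
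\[
 Q^tY^{-1}P(\xi+Z/Q)=\sum_jQ^{t-j}Y^{-1}P^{[j]}(\xi)Z^j
 \longrightarrow\prod_{i=1}^t(Z-i)
\]
coefficient by coefficient. For large $Q$, the left-hand side thus changes sign
on each of the intervals $(i-\frac12,i+\frac12)$ with $1\le i\le t$.
\end{proof}

\section{Proof of Theorems A, B and C}\label{sec:proofs}

Take $t=1$ for Theorems A and B. Choose $\delta>0$, small in terms of $n$ and
$\varepsilon$ only, such that $1/(u+r\delta)>1/u-\varepsilon$. If $K$ is
$\delta$-regular, Proposition \ref{prop:constr} gives numbers $\alpha$ of degree
$n$ over $K$, and algebraic integers $\alpha$ of degree $n+1$ over $K$, having
$t$ distinct real conjugates $\alpha_i$ over $K$ with
\[
 0<|\xi-\alpha_i|\le(t+1)/Q\ll H_K(\alpha)^{-1/(u+r\delta)}.
\]
As $Q$ is arbitrarily large, there are infinitely many numbers of each kind, and
their heights tend to infinity. They eventually satisfy
$|\xi-\alpha_i|\le H_K(\alpha)^{-1/u+\varepsilon}$. Since
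$1/u=2(n+1)/(t(t+1))$, Proposition \ref{prop:given} yields Theorem C and parts
(i) and (ii) of Theorem B.

For $t=1$, inequality \eqref{eq:reg} implies that
\[
 H_K(P)\max\big(1,\,Q|P(\xi)|/\|P\|\big)\gg Q^{1/r-\delta}.
\]
Put $X=Q^{1/r-2\delta}$. If $H_K(P)\le X$ and $Q$ is large, it follows that
$H_K(P)|P(\xi)|/\|P\|\gg Q^{-n/r-\delta}$. For small enough $\delta$ and large
$Q$, this lower bound exceeds $X^{-n-\varepsilon}$. This proves part (iii).

We turn to Theorem A. By Proposition \ref{prop:large} and the above, its
conclusion holds for all but finitely many tame fields. It remains to check that
a field $K$ for which it fails is tame. For such a field, we have
$|\xi-\alpha|\gg H_K(\alpha)^{-r}$ for all $\alpha$ of degree at most $n$ over
$K$. The roots $\alpha$ of a non-zero $P\in K[T]_{\le n}$ satisfy
$H_K(\alpha)\ll H_K(P)$, and so
\[
 \frac{|P(\xi)|}{\|P\|}\asymp\prod_\alpha\frac{|\xi-\alpha|}{\max(1,|\alpha|)}
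 \gg\prod_\alpha\min(1,|\xi-\alpha|)\gg H_K(P)^{-nr}.
\]
Thus $K$ is tame, and Theorem A is proved. \qed

\begin{remark}
If $\xi$ is not a $U$-number in Mahler's classification, then taking norms down
to $\Q$ shows that every real number field is tame. For such $\xi$, properties
(i), (ii) and (iii) of Theorem B therefore hold for all but finitely many real
number fields, with no restriction on the degree.
\end{remark}

\end{document}
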